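\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
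\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\title[Wild and free actions]{Wild and free group actions on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group action on a complex projective variety is called wild if all of its orbits are Zariski dense. We show that, for a wild action of an arbitrary group, an element has a periodic point if and only if it has one on the Albanese variety. We deduce a characterisation, in all dimensions, of the finitely generated groups that act freely on a projective variety. They are exactly the groups that act freely on an abelian variety, or equivalently the groups of integral affine transformations whose elements of infinite order have no real fixed point. Each of them also acts freely on a simply connected projective manifold. The main geometric step is that a Calabi--Yau manifold with a wild group containing a parabolic element has even dimension.
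\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

We work over $\CC$. Let $\Gamma$ be a group acting by automorphisms on an irreducible projective variety $X$. We call the action \emph{wild} if $X$ and $\emptyset$ are the only $\Gamma$-invariant Zariski closed subsets, and \emph{free} if every point has trivial stabiliser. The two notions are closely related: a free action stays free on a minimal invariant closed subset, and each component of that subset is wild for its stabiliser.

For $\Gamma=\ZZ$, wildness was introduced by Reichstein--Rogalski--Zhang, who conjectured that it occurs only on abelian varieties (\cite[Conjecture~0.3]{RRZ06}). In dimension three, Oguiso--Zhang \cite{OZ22} reduced this conjecture to Calabi--Yau threefolds, and Jia--Wang \cite{JW22} did the same for compact K\"ahler spaces. For large groups, Cantat--Paris-Romaskevich--Xie \cite{CPX22} proved that a compact K\"ahler threefold with a free action of a non-abelian free group is a torus. Such actions do exist on abelian threefolds, and are related to the affine actions of Margulis \cite{Mar83}.

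These results suggest that, in the absence of invariant subvarieties, only a torus can prevent periodic points. Our first theorem confirms this for all groups and all dimensions.

\begin{theorem}\label{thm:wild}
Let $\Gamma$ be a group acting wildly on an irreducible projective variety $X$. Then $X$ is smooth, and an element of $\Gamma$ has a periodic point on $X$ if and only if it has a periodic point on $\Alb(X)$.
\end{theorem}

Here $\Gamma$ acts on $\Alb(X)$ by the affine maps for which the Albanese morphism is equivariant. Automorphisms of abelian varieties are never required to fix the origin.

Theorem~\ref{thm:wild} leads to a description of the groups that can act freely.

\begin{theorem}\label{thm:free}
For a finitely generated group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ acts freely on a projective variety.
\item $\Gamma$ acts freely on an abelian variety.
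\item For some $m\geq 1$, the group $\Gamma$ embeds in $\ZZ^m\rtimes\GL_m(\ZZ)$ in such a way that no element of infinite order fixes a point of $\RR^m$.
\item $\Gamma$ acts freely on a simply connected projective manifold.
\end{enumerate}
For torsion-free groups, {\rm(1)} and {\rm(2)} are equivalent without finite generation.
\end{theorem}

\begin{corollary}\label{cor:groups}
\leavevmode
\begin{enumerate}
\item A finitely generated group acting freely on a projective variety is linear over $\ZZ$.
\item A lattice in a simple real algebraic group of real rank at least two does not act freely on any projective variety.
\item The free group on two generators acts freely on a simply connected projective manifold.
\end{enumerate}
\end{corollary}

By Theorem~\ref{thm:free}~(4), wildness cannot be omitted from Theorem~\ref{thm:wild}.

A projective manifold $Y$ of dimension $n\geq 2$ is a \emph{Calabi--Yau manifold in the strict sense} if $\pi_1(Y)=1$, $K_Y\sim 0$ and $H^0(Y,\Omega_Y^j)=0$ for $0<j<n$. We call an automorphism of such a manifold \emph{parabolic} if it has infinite order and zero entropy. The essential case of Theorem~\ref{thm:wild} is that of odd-dimensional $Y$, where $\chi(\OO_Y)=0$.

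\begin{theorem}\label{thm:CY}
Let $Y$ be a Calabi--Yau manifold in the strict sense, and let $\Gamma\leq\Aut(Y)$ act wildly.
\begin{enumerate}
\item If $\Gamma$ contains a parabolic element, then $\dim Y$ is even, and $Y$ has a fibration whose general fibre is an abelian variety of dimension $\frac12\dim Y$.
\item Every element of $\Gamma$ has a periodic point.
\end{enumerate}
\end{theorem}

Our proofs use two cases of abundance from the recent preprints \cite{OAI26a,OAI26b,OAI26c}; they are stated in Theorem~\ref{thm:abundance}. For $\Gamma=\ZZ$, Theorem~\ref{thm:wild} excludes the Calabi--Yau alternative in \cite[Theorem~1.7]{JW22} and its analogues in higher dimension. We do not treat the uniruled case of the conjecture of \cite{RRZ06}.

Theorem~\ref{thm:free} fails for general compact complex manifolds (Remark~\ref{rem:nonkahler}). We leave the intermediate case open.

\begin{question}
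Does every finitely generated group acting freely on a compact K\"ahler space act freely on a complex torus?
\end{question}

\medskip
\noindent
\textbf{Difficulty for non-cyclic groups.}
A parabolic automorphism preserves a nef divisor class, and hence a fibration once abundance is known. This contradicts wildness when the automorphism generates the group (cf.~\cite[Theorem~7.4]{OZ22}). A larger group need not preserve any fibration, and parabolic automorphisms without periodic points do exist, for example on suitable fibre products of rational elliptic surfaces \cite{Sch88}. We therefore compare the fibration with its translates under the whole group. A degree estimate shows that the irregularity of a general fibre is at least the dimension of the base (Lemma~\ref{lem:irregular}). On the other hand, the orbits of the connected automorphism groups of the fibres map finitely to the base of a general translate (Lemma~\ref{lem:transverse}). These two facts force the fibres to be abelian of half dimension.

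Elements of positive entropy are treated by Hodge theory, as was done in dimensions three and four in \cite[Section~6]{OZ22}. In arbitrary dimension we use an estimate for the eigenvalues on $H^{p,q}$ (Proposition~\ref{prop:eigenvalue}), in the spirit of Dinh's inequality \cite{Din05}. It rests on the theory of Lefschetz modules, which goes back to Cattani--Kaplan--Schmid \cite{CKS87} and which we use in the form given by Amini--Huh--Larson \cite{AHL25}.

\subsection*{Structure of the paper}
Section~\ref{sec:preliminaries} contains the basic properties of wild actions and the results that we quote. Section~\ref{sec:technical} deals with automorphisms of positive entropy. Theorem~\ref{thm:CY} is proved in Section~\ref{sec:CY}, and Theorem~\ref{thm:wild} in Section~\ref{sec:wild}. In Section~\ref{sec:free} we prove Theorem~\ref{thm:free} and Corollary~\ref{cor:groups}.

\section{Preliminaries}\label{sec:preliminaries}

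Manifolds are connected. We write $N^1(X)$ for the real N\'eron--Severi space and $q(X)=\dim\Alb(X)$. For an automorphism $f$ of a projective manifold $X$ of dimension $n$, the dynamical degree $d_s(f)$ is the spectral radius of $f^*$ on $H^{s,s}(X)$. By duality, $d_s(f^{-1})=d_{n-s}(f)$. The entropy of $f$ is $\log\max_s d_s(f)$, by the Gromov--Yomdin theorem.

\subsection{Basic properties of wild actions}

\begin{lemma}[{cf.~\cite[Lemmas~2.1 and~2.8]{JW22}}]\label{lem:basic}
Let $\Gamma$ act wildly on an irreducible projective variety $X$.
\begin{enumerate}
\item $X$ is smooth, and every subgroup of finite index acts wildly.
\item Let $X\dashrightarrow S$ be an equivariant dominant rational map to a projective variety on which $\Gamma$ acts by automorphisms. Then this map is a smooth morphism, and the action on $S$ is wild.
\item Let $\CC\subseteq\mathbf K\subseteq\CC(X)$ be a $\Gamma$-stable subfield which is algebraically closed in $\CC(X)$. Then $\mathbf K=\CC(S)$ for a morphism $X\to S$ as in {\rm(2)} with connected fibres.
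\item Let $\widetilde X\to X$ be a connected finite \'etale cover, and let $\widetilde\Gamma\leq\Aut(\widetilde X)$ be the group of all lifts of elements of $\Gamma$. Then the elements that lift form a subgroup of finite index in $\Gamma$, and $\widetilde\Gamma$ acts wildly.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The singular locus is invariant. If a proper closed subset is invariant under a subgroup of finite index, then the union of its translates is a proper closed invariant subset.

(2) The indeterminacy locus is invariant, hence empty. Taking preimages shows that the action on $S$ is wild, so $S$ is smooth. The critical locus is invariant, and is a proper subset by generic smoothness. Thus it is empty.

(3) Choose a rational map $X\dashrightarrow S_0$ with $\CC(S_0)=\mathbf K$. The closures of its general fibres are irreducible. Let $S$ be the closure of the set of these subvarieties in the Hilbert scheme of $X$. Then $S$ is birational to $S_0$, and $\Gamma$ acts on $S$ by automorphisms. Now apply (2).

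(4) There are finitely many \'etale covers of $X$ of a given degree, which gives the first claim. The second follows from (1) by taking images in $X$.
\end{proof}

\subsection{Periodic points}

\begin{lemma}\label{lem:lefschetz}
Let $f$ be an automorphism of a projective manifold $X$ without periodic points. Then, for each $p$, the eigenvalues of $f^*$ on
\[
\bigoplus_{q\ \mathrm{even}}H^{p,q}(X)\qquad\text{and}\qquad\bigoplus_{q\ \mathrm{odd}}H^{p,q}(X)
\]
agree with multiplicities. In particular, $\chi(\OO_X)=0$.
\end{lemma}

\begin{proof}
By the holomorphic Lefschetz formula \cite{AB68} for $\Omega_X^p$, the traces of $(f^*)^m$ on the two spaces agree for all $m\geq1$. These traces determine the eigenvalues, since $f^*$ is invertible.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $f(x)=\alpha(x)+b$ be an automorphism of an abelian variety $T$, where $\alpha$ is a group automorphism.
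\begin{enumerate}
\item If $f(x)-x$ is a torsion point, then $x$ is periodic.
\item If $f$ has no periodic point, then $b$ has infinite order in $T/(\alpha-1)T$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f(x)-x\in T[k]$, then $f$ permutes the finite set $x+T[k]$. This proves (1). Torsion points of a quotient of $T$ lift to torsion points. So if the image of $b$ has finite order, then $b+(\alpha-1)x$ is torsion for some $x$, and (1) applies.
\end{proof}

\subsection{Auxiliary results}

\begin{theorem}\label{thm:abundance}
Let $Y$ be a projective manifold.
\begin{enumerate}
\item If $Y$ is not uniruled, then $\kappa(Y)\geq0$.
\item If $K_Y\sim0$ and $q(Y)=0$, then every nef $\QQ$-divisor on $Y$ is semi-ample.
\end{enumerate}
\end{theorem}

In (1), $K_Y$ is pseudo-effective by \cite{BDPP13}. So $Y$ has a minimal model by \cite[Theorem~1.1]{OAI26b}, and this model is good by \cite[Theorem~1.1]{OAI26a}. Part (2) is \cite[Corollary~1.2]{OAI26c}, because numerical and $\QQ$-linear equivalence coincide when $q(Y)=0$.

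We write $N_\sigma(P)$ for the negative part of the divisorial Zariski decomposition of a pseudo-effective $\RR$-divisor $P$. Its components are linearly independent in $N^1(Y)$, and $N_\sigma(P)\leq P$ if $P$ is effective (\cite[Chapter~III]{Nak04}). Covering families of curves are assumed to have irreducible general member.

\begin{theorem}\label{thm:psef}
Let $Y$ be a projective manifold.
\begin{enumerate}
\item {\rm(\cite{CP19})} If $K_Y$ is pseudo-effective, then $-c_1(\cW)$ is pseudo-effective for every saturated subsheaf $\cW\subseteq T_Y$.
\item {\rm(\cite[Theorem~1.3]{Leh15})} Let $P$ be a pseudo-effective $\RR$-divisor. There is a dominant rational map $Y\dashrightarrow Z$, the pseudo-effective reduction of $P$, which contracts the general member of every covering family of curves of $P$-degree zero. If $Z$ is a point, then $P\equiv N_\sigma(P)$.
\end{enumerate}
\end{theorem}

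We also use two classical facts about a projective manifold $F$ with $K_F\sim0$ (see \cite{Bea83}). The Albanese map of $F$ is surjective with connected fibres. The group $\Aut_0(F)$ is an abelian variety, and its action by translations on $\Alb(F)$ defines an isogeny. In particular, all orbits of $\Aut_0(F)$ have dimension $q(F)$.

\section{A technical lemma}\label{sec:technical}

The purpose of this section is the following statement, which does not involve wildness.

\begin{lemma}\label{lem:entropy}
Let $X$ be a projective manifold of dimension $n$ with $H^0(X,\Omega^k_X)=0$ for all odd $k<n$. Then every automorphism of $X$ of positive entropy has a periodic point.
\end{lemma}

We begin with linear algebra. A \emph{Lefschetz module} $(V,R,\cK,Q)$ of degree $m$ consists of
\begin{itemize}
\item a finite-dimensional graded real vector space $V=\bigoplus_{i\geq0}V^i$;
\item a commutative graded algebra $R$ of endomorphisms of $V$, generated by $R^1$, and a non-empty open convex cone $\cK\subseteq R^1$;
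\item a non-degenerate symmetric bilinear form $Q$ for which all elements of $R$ are self-adjoint, and $Q(V^i,V^j)=0$ unless $i+j=m$.
\end{itemize}
For all $\eta\in\cK$ and $i\leq m/2$, one requires that $\eta^{m-2i}\colon V^i\to V^{m-i}$ be bijective, and that $(-1)^iQ(v,\eta^{m-2i}v)$ be positive definite on $V^i\cap\Ker\eta^{m-2i+1}$.

An \emph{automorphism} of a Lefschetz module is a degree-preserving isometry $\varphi$ of $(V,Q)$ such that $\varphi\cK\varphi^{-1}=\cK$. It acts on each $R^s$ by conjugation.

For $\ell\in R^1$ and $j\geq0$, consider the graded $R$-module
\[
P_j=\frac{\Ker\ell^{j+1}}{\Ker\ell^{j}+\ell\Ker\ell^{j+2}}.
\]
It has a basis given by the generators of the Jordan chains of $\ell$ of length $j+1$. Note that $\ell$ acts as zero on $P_j$.

\begin{theorem}[{\cite[Theorem~1.4 and Corollary~1.11]{AHL25}}]\label{thm:AHL}
Let $(V,R,\cK,Q)$ be a Lefschetz module of degree $m$.
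\begin{enumerate}
\item The closure $\overline{\cK}$ contains no line.
\item If $\ell\in\overline{\cK}$, then $P_j$, with the images of $R$ and $\cK$ and the form $Q(u,\ell^jv)$, is a Lefschetz module of degree $m-j$.
\end{enumerate}
\end{theorem}

Part (2) is the cited corollary. For (1), suppose that $\pm\ell\in\overline{\cK}$. The cited theorem then gives the hard Lefschetz property on each indecomposable graded $\RR[\ell]$-summand of $V$ for every element of $\RR\ell$, including zero. Hence each summand lies in a single degree, and $\ell=0$.

\begin{lemma}\label{lem:module}
Let $\varphi$ be an automorphism of a Lefschetz module, and let $\mu\in\CC$ be an eigenvalue of $\varphi$ on $V^i$. Then there are integers $s,t\geq0$ and positive eigenvalues $\alpha$ and $\beta$ of $\varphi$, on $R^s$ and $R^t$ respectively, such that
\[
|\mu|^2=\alpha/\beta\qquad\text{and}\qquad V^{i-s}\neq0.
\]
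\end{lemma}

\begin{proof}
We use induction on $\dim R^1$. If $R^1=0$, then $V$ is concentrated in degree $m/2$ and $Q$ is definite. So $|\mu|=1$, and we take $s=t=0$.

Assume that $R^1\neq0$. By Theorem~\ref{thm:AHL}~(1) and the Perron--Frobenius theorem for cones, there are $0\neq\ell\in\overline{\cK}$ and $\lambda>0$ with $\varphi\ell=\lambda\ell\varphi$. Then $\varphi$ acts on each $P_j$, and
\[
Q(\varphi u,\ell^j\varphi v)=\lambda^{-j}Q(u,\ell^jv).
\]
Thus $\varphi_j=\lambda^{j/2}\varphi$ is an automorphism of the Lefschetz module $P_j$. The image $R_j$ of $R$ in $\End(P_j)$ satisfies $\dim R_j^1<\dim R^1$.

The kernels and images of the powers of $\ell$ give a $\varphi$-stable filtration of $V$. Its successive quotients are identified with the modules $P_j$ through the maps $\ell^e$, for $0\leq e\leq j$. Hence
\[
\mu=\lambda^{e-j/2}\mu'
\]
for some $0\leq e\leq j$ and some eigenvalue $\mu'$ of $\varphi_j$ on $P_j^{i-e}$. By induction, $|\mu'|^2=\alpha'/\beta'$, where $\alpha'$ and $\beta'$ are positive eigenvalues on $R_j^{s'}$ and $R_j^{t'}$, and $P_j^{i-e-s'}\neq0$.

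Let $0\leq c\leq j$. If $r\in R$ satisfies $\ell^cr=0$, then $rV\subseteq\Ker\ell^j$, so $r$ acts as zero on $P_j$. Thus $\ell^cr\mapsto r|_{P_j}$ is a well-defined surjection $\ell^cR\to R_j$. It follows that
\[
\alpha=\lambda^e\alpha'\qquad\text{and}\qquad\beta=\lambda^{j-e}\beta'
\]
are eigenvalues of $\varphi$ on $R^{e+s'}$ and $R^{j-e+t'}$. We have $|\mu|^2=\alpha/\beta$ and $V^{i-e-s'}\neq0$, as required.
\end{proof}

\begin{proposition}\label{prop:eigenvalue}
Let $f$ be an automorphism of a projective manifold $X$, and put $d=\max_s d_s(f)$. For every eigenvalue $\mu$ of $f^*$ on $H^{p,q}(X)$, there is $s\geq0$ such that
\[
|\mu|^2\leq d\cdot d_s(f)\qquad\text{and}\qquad H^{p-s,q-s}(X)\neq0.
\]
\end{proposition}

\begin{proof}
By complex conjugation we may assume that $k=q-p\geq0$. Let $n=\dim X$, and regard $V=\bigoplus_iH^{i,i+k}(X)$ as a real vector space graded by $i$. Let $R$ be the algebra generated by the cup products with classes in $H^{1,1}(X,\RR)$, and let $\cK$ be the image of the K\"ahler cone. Set
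\[
Q(u,v)=\operatorname{Re}\Big((\sqrt{-1})^{-k}(-1)^{k(k-1)/2}\int_Xu\wedge\overline v\Big).
\]
By the hard Lefschetz theorem and the Hodge--Riemann relations, this is a Lefschetz module of degree $n-k$, and $f^*$ is an automorphism of it.

Each $R^s$ is an $f^*$-equivariant subquotient of $H^{s,s}(X,\RR)$. Hence the numbers given by Lemma~\ref{lem:module} satisfy $\alpha\leq d_s(f)$ and $\beta^{-1}\leq d_t(f^{-1})\leq d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Suppose that $f$ has positive entropy and no periodic point. Let $p$ be the smallest index with $d_p(f)=d$. Since $d>1$, we have $p\geq1$. By Lemma~\ref{lem:lefschetz}, $f^*$ has an eigenvalue of modulus $d$ on some $H^{p,q}(X)$ with $q-p$ odd.

Take $s$ as in Proposition~\ref{prop:eigenvalue}. Then $d_s(f)\geq d$, so $s\geq p$. As $H^{p-s,q-s}(X)\neq0$, we get $s=p$ and $H^{0,q-p}(X)\neq0$. But $q-p$ is odd and smaller than $n$, a contradiction.
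\end{proof}

\section{Wild actions on Calabi--Yau manifolds}\label{sec:CY}

Throughout this section, $Y$ is a Calabi--Yau manifold in the strict sense of dimension $n$, and $\Gamma\leq\Aut(Y)$ acts wildly. We identify $\Pic(Y)\otimes\QQ$ with the set of rational points of $N^1(Y)$.

\subsection{Two consequences of wildness}

\begin{lemma}\label{lem:primitive}
Let $\CC\subseteq\mathbf K\subseteq\CC(Y)$ be a $\Gamma$-stable subfield which is algebraically closed in $\CC(Y)$. Then $\mathbf K=\CC$ or $\mathbf K=\CC(Y)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}~(3), $\mathbf K$ comes from a smooth morphism $Y\to S$ with connected fibres. Let $F$ be a fibre, and let $r=\dim F$. Since $Y$ is simply connected, so is $S$. The global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Del71} then shows that $H^r(Y,\QQ)\to H^r(F,\QQ)$ is surjective. As $K_F\sim0$, we obtain $H^{r,0}(Y)\neq0$. Hence $r=0$ or $r=n$.
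\end{proof}

\begin{lemma}\label{lem:curves}
Let $C$ be a general member of a covering family of curves on $Y$. If a pseudo-effective class $P$ satisfies $P\cdot\gamma(C)=0$ for all $\gamma\in\Gamma$, then $P\equiv0$.
\end{lemma}

\begin{proof}
Consider the rational functions that are constant on the general member of every $\Gamma$-translate of the family. They form a $\Gamma$-stable proper subfield which is algebraically closed in $\CC(Y)$. By Lemma~\ref{lem:primitive}, this field is $\CC$. So the pseudo-effective reduction of $P$ is constant, and $P\equiv E:=N_\sigma(P)$ by Theorem~\ref{thm:psef}~(2).

The same reasoning applies to any finite sum $E'$ of translates of $E$. It gives $E'\equiv N_\sigma(E')\leq E'$, hence $E'=N_\sigma(E')$. Thus $E'$ has at most $\dim N^1(Y)$ components. The union of all translates of the support of $E$ is therefore a proper closed invariant subset, and so $E=0$.
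\end{proof}

\subsection{The fibration of a parabolic element}

Let $g\in\Gamma$ be parabolic, and fix an ample divisor $H$. By Kronecker's theorem, after replacing $g$ by a power, we have $g^*=\exp N$ on $N^1(Y)$ with $N$ rational and nilpotent. Since $\Aut_0(Y)$ is trivial, the stabiliser of an ample class is finite. Hence $NH\neq0$. Write
\[
(g^m)^*H=m^kL+m^{k-1}M+\cdots,\qquad L=\frac{N^kH}{k!}\neq0,\qquad M=\frac{N^{k-1}H}{(k-1)!},
\]
where $N^{k+1}H=0$. Letting $m\to\pm\infty$, we see that $L$ is nef and $k$ is even. Moreover,
\begin{equation}\label{eq:shift}
g^*L=L,\qquad (g^m)^*M=M+mkL.
\end{equation}
If $C$ is a curve with $L\cdot C=0$, then the polynomial $(g^m)^*H\cdot C$ is positive on $\ZZ$ and has degree at most $k-1$. As $k-1$ is odd, we get
\begin{equation}\label{eq:trivial}
L\cdot C=0\quad\Longrightarrow\quad M\cdot C=0.
\end{equation}

By Theorem~\ref{thm:abundance}~(2), $L$ is the pull-back of an ample $\QQ$-divisor under a $g$-equivariant surjective morphism with connected fibres
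\[
\phi\colon Y\longrightarrow B.
\]
A general fibre $F$ is smooth with $K_F\sim0$. Put
\[
a=\dim B\geq1,\qquad q=q(F).
\]
The Albanese torsor of the generic fibre of $\phi$ gives a factorisation
\[
Y\overset{\psi}{\dashrightarrow}S\longrightarrow B,
\]
where $S$ is a projective manifold of dimension $a+q$. The restriction of $\psi$ to $F$ is the Albanese map of $F$. Thus $\CC(S)$ is algebraically closed in $\CC(Y)$. By functoriality, $g$ induces a birational self-map $g_S$ of $S$.

\begin{lemma}\label{lem:irregular}
We have $q\geq a$.
\end{lemma}

\begin{proof}
We denote divisors and their pull-backs by the same letter. By \eqref{eq:trivial}, $M$ is numerically trivial on the fibres of $\phi$, so it is torsion on the generic fibre of $\psi$. On a resolution of $\psi$, it is therefore $\QQ$-linearly equivalent to a divisor whose support does not dominate $S$. Choose a very ample divisor $A$ on $S$ such that both $A+M$ and $A-M$ are $\QQ$-effective on this resolution.

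For $m\in\ZZ$, let $S_m$ be a resolution of the graph of $g_S^m$, and let $A_0$ and $A_m$ be the pull-backs of $A$ by its two projections to $S$. They are nef and big. By \eqref{eq:shift}, on a suitable model of $Y$ we have
\[
A_m+A_0\mp mkL=(g^m)^*(A\mp M)+(A\pm M).
\]
Hence
\begin{equation}\label{eq:psef}
A_m+A_0-|m|kL\quad\text{is pseudo-effective on }S_m.
\end{equation}

Put $e=a+q$ and $\delta_j(m)=A_m^j\cdot A_0^{e-j}>0$. Fix a rational number
\[
c>a\,\frac{L^{a-1}\cdot A^{q+1}}{L^a\cdot A^q},
\]
where the intersection numbers are computed on $S$; the denominator is positive. Let $W\subseteq S_m$ be the intersection of $q$ general members of $|A_0|$. It is irreducible of dimension $a$. By Siu's inequality \cite[Theorem~2.2.15]{Laz04}, the divisor $(cL-A_0)|_W$ is big. Intersecting it with $A_m^jA_0^{a-1-j}$ gives
\[
\delta_j(m)\leq c\,L\cdot A_m^j\cdot A_0^{e-1-j}\qquad(0\leq j<a).
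\]
Together with \eqref{eq:psef}, this yields
\[
\frac{|m|k}{c}\,\delta_j(m)\leq\delta_j(m)+\delta_{j+1}(m)\qquad(0\leq j<a).
\]
So $\delta_0(m)<\dots<\delta_a(m)$ whenever $|m|$ is large. Since $\delta_j(-m)=\delta_{e-j}(m)$, we also have $\delta_{e-a}(m)>\dots>\delta_e(m)$. These two chains are compatible only if $a\leq e-a=q$.
\end{proof}

\subsection{Translates of the fibration}

Give $\Gamma$ the Zariski topology induced by its representation on $N^1(Y)$. After passing to a subgroup of finite index, which is still wild, we may assume that $\Gamma$ is irreducible in this topology. The element $g$ plays no further role.

Let $O$ be a general orbit of $\Aut_0(F)$ in a general fibre $F$. It is an abelian variety of dimension $q\geq1$. Consider the open subset
\[
U=\{\gamma\in\Gamma\mid(\gamma^*L)^q\cdot O\neq0\}.
\]
A nef and big divisor on an abelian variety is ample. So $\gamma\in U$ exactly when $\phi\circ\gamma$ is finite on $O$.

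\begin{lemma}\label{lem:transverse}
The set $U$ is not empty.
\end{lemma}

\begin{proof}
Suppose that $U=\emptyset$. Let $\cA$ be the connected automorphism group of the generic fibre of $\phi$. It is an abelian variety over $\CC(B)$. Let $\cV\subseteq T_Y$ be the saturated subsheaf of rank $q$ tangent to its orbits.

\smallskip
\emph{Step 1. We attach a foliation to each $\gamma\in\Gamma$.}
Pull $\gamma^*L$ back to $\cA$ by the orbit map of a geometric point of the generic fibre. The resulting numerical class does not depend on the point. It is nef, and it is not ample because $\gamma\notin U$. The identity component of its kernel is thus a non-zero abelian subvariety $\cA_\gamma\subseteq\cA$, defined over $\CC(B)$. The orbits of $\cA_\gamma$ are contracted by $\phi\circ\gamma$.

Let $\cW_\gamma\subseteq T_Y$ be the saturated subsheaf tangent to these orbits, let $r$ be its rank, and put $P_\gamma=-c_1(\cW_\gamma)$. Note that $0<r<n$. The class $P_\gamma$ is pseudo-effective by Theorem~\ref{thm:psef}~(1). It is not zero: otherwise $\det\cW_\gamma$ would be trivial, as $Y$ is simply connected, and would give a non-zero section of $\bigwedge^rT_Y\simeq\Omega_Y^{n-r}$.

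\smallskip
\emph{Step 2. There are only finitely many classes $P_\gamma$.}
By Poincar\'e's reducibility theorem, $\cA_\gamma$ is the image of an endomorphism of $\cA$. The differential of such an endomorphism is a rational endomorphism of $\cV$. The additive group $\End(\cA)$ is finitely generated, so the poles of all these differentials are bounded by one effective divisor $D$. Thus every $\cW_\gamma$ is the saturation of the image of a homomorphism $\cV(-D)\to T_Y$. We obtain non-zero maps
\[
\textstyle\bigwedge^r(\cV(-D))\longrightarrow\det\cW_\gamma\longrightarrow\bigwedge^rT_Y.
\]
Choose an integer $c$ such that $\bigwedge^r(\cV(-D))\otimes\OO_Y(cH)$ and $\Omega^r_Y\otimes\OO_Y(cH)$ are globally generated for all $r\leq q$. Then $cH-P_\gamma$ and $cH+P_\gamma$ are effective. Since the pseudo-effective cone contains no line, the integral classes $P_\gamma$ lie in a bounded set. This proves the claim.

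\smallskip
\emph{Step 3. If $C\subseteq O$ is a general complete intersection curve, then $P_\gamma\cdot\gamma^{-1}(C)=0$.}
Fix $\gamma$. By Rosenlicht's theorem, there are a dense open subset $Y^\circ\subseteq Y$ and a morphism $Y^\circ\to Z$ whose fibres are orbits of $\cA_\gamma$. In particular, these fibres are compact and connected. Write $W_y$ for the fibre through $y$.

Let $F'=\gamma^{-1}(F)$ be a general fibre of $\phi\circ\gamma$, and let $y\in F'\cap Y^\circ$. Then $W_y\subseteq F'$. If $t\in\Aut_0(F')$ is close to the identity, then $t(W_y)$ lies in $Y^\circ$ and maps into a Stein open subset of $Z$, hence to a point. So $t(W_y)=W_{t(y)}$. Consequently, the foliation induced by $\cW_\gamma$ on $F'$ is invariant under $\Aut_0(F')$.

The sheaf $\cW_\gamma$ is a subbundle of $T_Y$ outside a subset of codimension at least two, and the general fibre $F'$ meets this subset in codimension at least two. The determinant of the induced foliation is therefore $(\det\cW_\gamma)|_{F'}$. This line bundle is invariant under $\Aut_0(F')$, so it is numerically trivial on the orbits of that abelian variety. One of these orbits is $\gamma^{-1}(O)$, and the claim follows.

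\smallskip
By Steps 2 and 3, $\Gamma$ is a finite union of closed sets of the form $\{\gamma\mid P\cdot\gamma^{-1}(C)=0\}$, where $P$ is non-zero and pseudo-effective. As $\Gamma$ is irreducible, one of these sets is all of $\Gamma$. The curves $C$ form a covering family, so this contradicts Lemma~\ref{lem:curves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
(1) We keep the notation above, and let $\gamma\in U$. Since $\phi\circ\gamma$ is finite on $O$, we have $q\leq a$. By Lemma~\ref{lem:irregular}, $q=a$, so $O$ maps onto $B$ under $\phi\circ\gamma$.

Let $F\to\overline B\to B$ be the Stein factorisation of $(\phi\circ\gamma)|_F$. By Blanchard's lemma, the action of $\Aut_0(F)$ descends to $\overline B$. It is transitive there, because $O$ maps onto $\overline B$. So $\overline B$ is an abelian variety of dimension $q(F)$, and $F\to\overline B$ is the Albanese map. We have shown that, for every $\gamma\in U$, the general fibres of $\psi$ are the connected components of the general fibres of
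\[
(\phi,\phi\circ\gamma)\colon Y\longrightarrow B\times B.
\]
Now let $\gamma\in U\cap U^{-1}$. This description holds for both $\gamma$ and $\gamma^{-1}$, and
\[
(\phi\circ\gamma^{-1},\phi)\circ\gamma=(\phi,\phi\circ\gamma).
\]
Hence $\gamma$ permutes the general fibres of $\psi$, that is, it preserves the subfield $\CC(S)$.

By Lemma~\ref{lem:transverse} and irreducibility, $U\cap U^{-1}$ is a dense open subset of $\Gamma$, so it generates $\Gamma$. Thus $\CC(S)$ is $\Gamma$-stable. Since $\dim S=2a>0$, Lemma~\ref{lem:primitive} shows that $\psi$ is birational. Therefore $n=2a$ and $F=O$.

(2) If $n$ is even, then $\chi(\OO_Y)=2$, and Lemma~\ref{lem:lefschetz} applies. If $n$ is odd, then by (1) every element of $\Gamma$ has finite order or positive entropy, and we conclude by Lemma~\ref{lem:entropy}.
\end{proof}

\section{Wild actions on projective varieties}\label{sec:wild}

The reduction to the previous section follows the pattern of \cite[Section~2]{OZ22} and \cite[Section~2]{JW22}.

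\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Smoothness is Lemma~\ref{lem:basic}~(1), and periodic points of $X$ map to periodic points of $\Alb(X)$. Let $\gamma\in\Gamma$ have no periodic point on $X$. We show that it has none on $\Alb(X)$. We are free to replace $\gamma$ by a positive power.

By Lemma~\ref{lem:basic}~(3), the maximal rationally connected fibration can be chosen to be a smooth equivariant morphism $\pi\colon X\to Y$, and the action on $Y$ is wild. Every fibre of $\pi$ has $\chi(\OO)=1$. By Lemma~\ref{lem:lefschetz}, the fibre over a periodic point would contain a periodic point. So $\gamma$ has no periodic point on $Y$.

The manifold $Y$ is not uniruled by \cite{GHS03}. By Theorem~\ref{thm:abundance}~(1), it carries a non-zero pluricanonical form. Pluricanonical representations have finite image (\cite[Theorem~14.10]{Uen75}), so this form is fixed by a subgroup of finite index in $\Gamma$. Its zero locus is then empty, and $K_Y$ is torsion.

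Take a Beauville--Bogomolov cover
\[
\tau\colon\widetilde Y=T\times Y_1\times\dots\times Y_r\longrightarrow Y.
\]
Here $\tau$ is finite \'etale, $T$ is an abelian variety, and each $Y_i$ is hyperk\"ahler or Calabi--Yau in the strict sense. Every automorphism of $\widetilde Y$ respects this decomposition up to a permutation of the $Y_i$ (\cite[Section~3]{Bea83}). So the group of lifts of elements of $\Gamma$ has a subgroup of finite index that acts diagonally. By Lemma~\ref{lem:basic}, this subgroup acts wildly on every factor. We may assume that it contains a lift
\[
\widetilde\gamma=(\gamma_T,\gamma_1,\dots,\gamma_r)
\]
of $\gamma$. The lift has no periodic point.

Each $\gamma_i$ has a periodic point. For a hyperk\"ahler factor this follows from $\chi(\OO_{Y_i})>0$ and Lemma~\ref{lem:lefschetz}. For a Calabi--Yau factor it is Theorem~\ref{thm:CY}~(2). Hence $\gamma_T$ has no periodic point. By Lemma~\ref{lem:torus}~(2), there are an abelian variety $T'$, a point $b\in T'$ of infinite order, and a morphism $u\colon\widetilde Y\to T'$ with $u\circ\widetilde\gamma=u+b$.

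Define a morphism $v\colon X\to T'$ by
\[
v(x)=\sum_{\tau(y)=\pi(x)}u(y).
\]
Then $v\circ\gamma=v+(\deg\tau)b$. By the universal property of the Albanese variety, $v$ factors through a morphism $\Alb(X)\to T'$ satisfying the same equation. Since $(\deg\tau)b$ has infinite order, $\gamma$ has no periodic point on $\Alb(X)$.
\end{proof}

\section{Free actions}\label{sec:free}

We first construct the simply connected examples. The fibre product below is modelled on Schoen's threefolds \cite{Sch88}.

\begin{proposition}\label{prop:example}
For each $m\geq1$, the group $\ZZ^m\rtimes\GL_m(\ZZ)$ acts on a simply connected projective manifold $X_m$ of dimension $2m+1$ with the following property: an element without fixed points in $\RR^m$ has no fixed point on $X_m$.
\end{proposition}

\begin{proof}
Let $E$ be an elliptic curve. We let the affine map $x\mapsto\rho x+c$ act on $E\times E^m$ by
\[
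(t,x)\longmapsto(t,\rho x+ct).
\]
This action commutes with $-1$. It induces an action on the Kummer manifold $K$, which is the blow-up of $(E\times E^m)/\pm1$ at its singular points. The first projection gives an invariant morphism
\[
h\colon K\longrightarrow E/\pm1=\PP^1.
\]
It has connected fibres and a section, given by $x=0$. Away from the four branch points, it is a locally trivial bundle with fibre $E^m$.

Let $\Sigma\subseteq\PP^1$ be the image of the torsion subgroup of $E$. It is countable and contains the branch points. Choose $\theta\in\Aut(\PP^1)$ with $\theta(\Sigma)\cap\Sigma=\emptyset$, and set
\[
X_m=\{(y,z)\in K\times K\mid\theta(h(y))=h(z)\},
\]
with the diagonal action. The critical values of $\theta\circ h$ and of $h$ are disjoint, so $X_m$ is a projective manifold.

Suppose that $\gamma$ has no fixed point in $\RR^m$. Then neither has $\gamma^2$, since the midpoint of an orbit of length two would be fixed by $\gamma$. Write $\gamma^2(x)=\rho x+c$. As $c\notin(\rho-1)\RR^m$, there is an integral row vector $w$ with $w(\rho-1)=0$ and $wc\neq0$. A fixed point of $\gamma$ on $K$ lies over the image of a point $(t,x)$ fixed by $\gamma^2$. Then $(\rho-1)x+ct=0$, so $(wc)t=0$ and $t$ is torsion. Thus $h$ maps all fixed points of $\gamma$ into $\Sigma$. By the choice of $\theta$, the element $\gamma$ has no fixed point on $X_m$.

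It remains to compute the fundamental group. The fibration $X_m\to\PP^1$ has a section, so $\pi_1(X_m)$ is generated by loops in a general fibre $E^m\times E^m$. Let $\Delta$ be a small disc around a critical value of $h$. The space $h^{-1}(\Delta)$ is obtained from a space retracting onto $E^m/\pm1$ by replacing finitely many points with copies of $\PP^m$. The quotient $E^m/\pm1$ is simply connected, because $\ZZ^{2m}\rtimes\{\pm1\}$ is generated by point reflections. Hence $h^{-1}(\Delta)$ is simply connected. Near a critical value of either factor, $X_m$ is isomorphic to $h^{-1}(\Delta)\times E^m$. So the loops in each of the two factors of the general fibre are trivial in $X_m$, and $\pi_1(X_m)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
$(1)\Rightarrow(2)$. Let $\Gamma$ act freely on $X$, and let $Z\subseteq X$ be a minimal non-empty invariant closed subset. Then $Z$ is smooth. Let $Z_1,\dots,Z_r$ be its components. By minimality, the stabiliser of $Z_1$ acts wildly on $Z_1$. The group $\Gamma$ acts on the abelian variety
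\[
A=\Alb(Z_1)\times\dots\times\Alb(Z_r).
\]
If $\gamma\in\Gamma$ has infinite order, then $\gamma^{r!}$ preserves each $Z_i$ and has no periodic point on $Z_1$. By Theorem~\ref{thm:wild}, it has none on $\Alb(Z_1)$. Hence $\gamma$ has no fixed point on $A$. This proves the assertion for torsion-free groups, finitely generated or not.

If $\Gamma$ is finitely generated, it has a torsion-free normal subgroup $\Gamma_0$ of finite index by \cite{BL83}. By \cite{AK57}, the finite group $\Gamma/\Gamma_0$ acts freely by affine maps on a real torus $\Lambda_\RR/\Lambda$. Let it act on a second copy of this torus through its linear part. We get a free holomorphic action on the abelian variety
\[
A_0=\Lambda\otimes_\ZZ\big(\CC/\ZZ[\sqrt{-1}]\big)\simeq(\Lambda_\RR/\Lambda)^2.
\]
Non-trivial elements of finite order in $\Gamma$ have no fixed point on $A_0$. So $\Gamma$ acts freely on $A\times A_0$.

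$(2)\Rightarrow(3)$. Let $\Gamma$ act freely on an abelian variety $A$. Let $\Lambda\subseteq A$ be the $\End(A)$-submodule generated by the points $\gamma(0)$, where $\gamma$ runs through a finite generating set. It is a finitely generated abelian group and is $\Gamma$-stable. So $\Gamma$ acts by integral affine maps on $\Lambda/\Lambda_{\mathrm{tors}}\simeq\ZZ^m$.

Suppose that $\gamma$ fixes a point of $\RR^m$. Then it fixes a point of $\QQ^m=\Lambda\otimes\QQ\subseteq A/A_{\mathrm{tors}}$. By Lemma~\ref{lem:torus}~(1), $\gamma$ has a periodic point on $A$, and so it has finite order. Finally, take $\Gamma_0$ as above. The direct sum of this affine action with the regular representation of $\Gamma/\Gamma_0$ is faithful and satisfies (3).

$(3)\Rightarrow(4)$. The elements of infinite order have no fixed point on the manifold $X_m$ of Proposition~\ref{prop:example}. By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ of finite index. By \cite{Ser58}, $\Gamma/\Gamma_0$ acts freely on a smooth complete intersection surface $X'$, which is simply connected. Then $\Gamma$ acts freely on $X_m\times X'$.

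The implications $(4)\Rightarrow(1)$ and $(2)\Rightarrow(1)$ are clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Part (1) follows from Theorem~\ref{thm:free}, since $\ZZ^m\rtimes\GL_m(\ZZ)$ is a subgroup of $\GL_{m+1}(\ZZ)$.

A lattice $\Gamma$ as in (2) is finitely generated and has elements of infinite order. It satisfies $H^1(\Gamma,V)=0$ for every finite-dimensional real representation $V$ (\cite[Chapter~IX]{Mar91}). So every affine action of $\Gamma$ on $\RR^m$ has a global fixed point, and condition (3) of Theorem~\ref{thm:free} fails.

For (3), apply Theorem~\ref{thm:free} to the free actions on abelian threefolds in \cite{CPX22}.
\end{proof}

\begin{remark}\label{rem:nonkahler}
The compact group $\SO(5)$ has even dimension, so it carries a left-invariant complex structure \cite{Sam53}. Every subgroup of $\SO(5)$ acts freely and holomorphically on it by left translations. Now consider the special orthogonal group over $\ZZ[\sqrt2]$ of the form
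\[
x_1^2+x_2^2+x_3^2-\sqrt2\,(x_4^2+x_5^2).
\]
It is a lattice in $\SO(3,2)$, and Galois conjugation embeds it in $\SO(5)$. Thus it acts freely on a compact complex manifold, although by Corollary~\ref{cor:groups}~(2) it acts freely on no projective variety.
\end{remark}

\end{document}
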